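\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\def\AA{\mathbb{A}}\def\CC{\mathbb{C}}\def\PP{\mathbb{P}}\def\ZZ{\mathbb{Z}}
\def\cO{\mathcal{O}}\def\cK{\mathcal{K}}\def\cM{\mathcal{M}}\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}\def\cX{\mathcal{X}}\def\cH{\mathcal{H}}
\def\fsl{\mathfrak{sl}}\def\fgl{\mathfrak{gl}}\def\git{/\!\!/}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}

\title{Plane instantons and hyperk\"ahler manifolds of degree two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We construct a locally complete family of polarized hyperk\"ahler manifolds of degree two in each dimension $2n\ge 6$, starting from the Uhlenbeck space of rank two bundles on $\PP^2$. For $n\ge4$ the deformations of this Fano variety are unobstructed and are given to first order by plane sextics. The singular locus of a general deformation is doubly covered by a general manifold of $K3^{[n]}$-type with a polarization of square two and divisibility one. For $n=3$, the general such manifold doubly covers the singular locus of a unique sextic in $\PP(1^{10},2)$. This answers two questions of Beri and Manivel.
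\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cK_n$ be the moduli space of pairs $(X,H)$, where $X$ is a complex hyperk\"ahler manifold of $K3^{[n]}$-type and $H$ is an ample class of Beauville--Bogomolov square $2$ and divisibility $1$. For $n\geq 2$ it is irreducible of dimension $20$. Each such $X$ has an antisymplectic involution $\iota$, acting on $H^2(X)$ as minus the reflection in $H$ \cite{debarre}, and the fixed locus of $\iota$ is connected \cite{fmos1}. The general member is well understood in the two lowest dimensions.
\begin{itemize}
\item For $n=1$, it is a double plane branched over a sextic curve.
\item For $n=2$, it is a double EPW sextic: the quotient $X/\iota$ is a sextic hypersurface of $\PP^5$, singular along a surface \cite{ogrady}.
\end{itemize}
For $n=3$, Beri and Manivel \cite{bm} studied a $19$-dimensional family of degenerate members, the Hilbert cubes of K3 surfaces of genus ten with the nef class $\cH_3-2\delta$. They proved that this class defines a morphism of degree two onto a sixfold in $\PP^9$. They asked whether this picture deforms to a locally complete family, and whether the image is normal.

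Few locally complete families have been constructed. Besides six examples of dimension at most eight (see \cite{debarre}), there are infinite series attached to cubic and Gushel--Mukai fourfolds \cite{blmnps,ppz}. None of these gives $\cK_n$ for $n\ge3$. In dimensions $2(a^2+1)$, hyperk\"ahler manifolds can also be obtained as moduli spaces of bundles on other hyperk\"ahler manifolds \cite{ogrady26}. Closer to our subject, Piroddi, R\'ios Ortiz, Rojas and Song \cite{prrs} showed that the general fourfolds of divisibility one and square $4$ or $6$ are the singular loci of a quartic in $\PP^9$ and of a cubic in $\PP^{14}$.

\medskip
In this paper we describe the general member of $\cK_n$ for every $n\ge3$. The input is a variety without moduli: the Uhlenbeck compactification $U_n$ of the space of stable rank two bundles on $\PP^2$ with $c_1=0$ and $c_2=n$. It is a singular Fano variety of dimension $4n-3$. Put $R_n=(\CC^3)^n\git SO_3$.

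\medskip\noindent{\it Definition.} A {\it Coble variety} is a projective variety $U$, \'etale locally isomorphic to $\AA^n\times R_n$ for some $n\geq 3$, such that $-K_U=6\Theta$ for an ample Cartier divisor $\Theta$.

\medskip
The singular locus $Y$ of $U$ is locally $\AA^n\times(\AA^n/\pm1)$. Along the smooth part of $Y$, the transverse singularity of $U$ is the cone over $\PP^{n-2}\times\PP^{n-2}$. The two rulings of this cone define a double cover $X\to Y$, with $X$ smooth of dimension $2n$. We call $X$ the {\it canonical cover}, and polarize it by the pullback $H$ of $\Theta$. The name comes from the Coble quartic, a moduli space of rank two bundles whose singular locus is a Kummer threefold \cite{nr}.

\begin{theorem}[Theorem \ref{main}]\label{A}
Let $n\ge4$. The Kuranishi space of $U_n$ is smooth, with tangent space $H^0(\PP^2,\cO(6))$. A general deformation $U$ of $U_n$ is a Coble variety, its canonical cover $(X,H)$ belongs to $\cK_n$, and $H^0(U,\Theta)\simeq H^0(X,H)$. A general member of $\cK_n$ is obtained in this way.
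\end{theorem}

For $n=3$ the variety $U_3$ is a hypersurface, so its general deformation is smooth. It still deforms to Coble varieties, and these provide equations for the sixfolds.

\begin{theorem}[Theorem \ref{sextic}]\label{B}
Let $(X,H)\in\cK_3$ be general. The sections of $H$ and $2H$ embed $X/\iota$ in $\PP(1^{10},2)$. There is a unique sextic hypersurface singular along $X/\iota$. In suitable coordinates its equation is
$$w^3+f_4(x_0,\dots,x_9)\,w+f_6(x_0,\dots,x_9)=0.$$
It is a Coble variety with canonical cover $X$, and its singular scheme is $X/\iota$. Every small locally trivial deformation of this sextic arises in the same way.
\end{theorem}

\begin{coro}[Corollaries \ref{image} and \ref{genusten}]
For $(X,H)\in\cK_3$ general, the fibres of $X\to\PP^9$ are exactly the orbits of $\iota$, but the image is not normal. For a very general K3 surface $S$ of genus ten, the image of $S^{[3]}$ by $|\cH_3-2\delta|$ is not normal either.
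\end{coro}

Our strategy owes much to Flapan, Macr\`i, O'Grady and Sacc\`a \cite{fmos2}. For polarizations of square two and divisibility {\it two}, they specialize a component of the fixed locus of the involution to an Uhlenbeck space of $\PP^2$ with odd $c_1$, and deduce that it is a Fano manifold. In divisibility one this component is absent. We therefore double the Mukai vector. This places $\Sym^2X$ as the singular locus of a larger symplectic variety, in which $U$ appears as a fixed component. The main work is to determine the singularities of that component, and to show that $U_n$ has no other deformations.

Section 2 treats the local structure and the first order deformations of $U_n$. Theorem \ref{A} is proved in section 3, and the sixfolds are studied in section 4. We do not obtain a rational parametrization of the pairs $(f_4,f_6)$.

\section{Some instanton geometry}

Throughout the paper, $n\ge3$.

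\subsection{Classical invariant theory}\label{inv}
We view $\fsl_2$ as a three-dimensional quadratic space, so that $PGL_2=SO_3$, and we let $N\subset\fsl_2$ be the nilpotent cone. For $k\ge3$, the quotient $R_k=\fsl_2^k\git SO_3$ is normal and Cohen--Macaulay, of dimension $3k-3$. Its functions are generated by the scalar products $(\xi_i,\xi_j)$ and the $3\times3$ determinants. The closed orbits are those of tuples spanning a nondegenerate subspace.

Where the Gram matrix has rank at least two, the quotient map is a principal $SO_3$-bundle. The remaining locus is $\Sing R_k\simeq\AA^k/\pm1$. By Luna's slice theorem, the transverse singularity at a point of rank one is $(\CC^{k-1}\oplus\CC^{k-1})\git SO_2$, the cone over $\PP^{k-2}\times\PP^{k-2}$. The Weyl group exchanges its rulings, so these are parametrized by $\AA^k\setminus0$.

We will need the two cones
$$Q_n=N^n\git SO_3\subset R_n,\qquad Q'_n=\Big\{\xi\in N^{2n}:\ \sum\xi_j=0\Big\}\git SO_3\subset R_{2n-1}.$$
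A Gram matrix of rank at most one with zero diagonal vanishes, so each cone meets the singular locus of the ambient space only at its vertex. Their dimensions are $2n-3$ and $4n-6$, hence the equations $(\xi_j,\xi_j)=0$ form regular sequences. Both cones are Cohen--Macaulay and smooth in codimension one, so they are normal.

The next lemma is a variant of Schlessinger's rigidity argument.

\begin{lemma}\label{extend}
The projection from the formal germ $(\AA^{4n}\times Q'_n,0)$ to $R_{2n-1}$ extends to any flat deformation of this germ over $\CC[[t]]$.
\end{lemma}

\begin{proof}
Let $V$ be the spectrum of the completed local ring, and $V^\circ$ the complement of $\AA^{4n}\times0$. It carries a principal $SO_3$-bundle, whose adjoint bundle $\mathcal A$ has tautological sections $\xi_j$.

The module $(\CC[\fsl_2^{2n-1}]\otimes\fsl_2)^{SO_3}$ is maximal Cohen--Macaulay, because the trace ring of generic $2\times2$ matrices is \cite{vdb}. The same holds for its restriction to $V$, which extends $\mathcal A$. Since $V\setminus V^\circ$ has codimension $4n-6\ge4$, we get $H^1(V^\circ,\mathcal A)=H^2(V^\circ,\mathcal A)=0$. So the principal bundle and the sections $\xi_j$ extend, order by order, to the thickenings of $V^\circ$. Their invariants extend to the thickenings of $V$, which are Cohen--Macaulay.
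\end{proof}

Now let $(V,\omega)$ be a symplectic vector space of dimension $2n$, and put
$$C=\{\xi\in\Hom(\CC^3,V):\ \xi^*\omega=0\}\git SO_3.$$
This is a normal symplectic cone of dimension $6n-6$, with singular locus $V/\pm1$ \cite{kls}.

\begin{lemma}\label{cone}
Every involution of the formal germ $(C,0)$ is conjugate to one induced by some $g\in GL(V)$ with $g^2=1$ and $g^*\omega=\pm\omega$.

Suppose that $g^*\omega=-\omega$, and let $V^\pm$ be the eigenspaces. Then the fixed locus of $g$ in $C$ is the union of
$$C_1=\Hom(\CC^3,V^+)\git SO_3\simeq R_n$$
and of an irreducible cone $C_2$ containing both $V^+/\pm1$ and $V^-/\pm1$.
\end{lemma}

\begin{proof}
The ring of $C$ is generated in degrees $2$ and $3$. The ideal $I$ of $\Sing C$ contains all elements of degree $3$ and no nonzero element of degree $2$. An automorphism preserves $\mathfrak m$ and $I+\mathfrak m^2$, hence the filtration by degree. Automorphisms acting trivially on the associated graded ring form a pro-unipotent group, so an involution is conjugate to a graded one, say $\gamma$.

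On the Veronese cone $V/\pm1$, and therefore on functions of degree two, $\gamma$ is induced by some $g\in GL(V)$. The image of $C$ in $\Sym^2V$ consists of the tensors of rank at most three with isotropic support. Thus $g$ preserves isotropic planes, and multiplies $\omega$ by a scalar. Since $n\ge3$, a general fibre of $C\to\Sym^2V$ consists of two distinct points $\pm\xi$. Hence $\gamma=\pm g$, and the symplectic similitudes act faithfully on $C$. This gives the first claim.

If $g^*\omega=-\omega$, then $V^\pm$ are Lagrangian. A closed orbit is fixed when $g\xi=\xi r$ for some $r\in SO_3$. The description of closed orbits shows that we can take $r^2=1$. The case $r=1$ gives $C_1$. Otherwise $r$ is conjugate to $\mathrm{diag}(1,-1,-1)$, and we get the image $C_2$ of
$$\{(u,v,v')\in V^+\times V^-\times V^-:\ \omega(u,v)=\omega(u,v')=0\}.$$
Every component of this set has dimension at least $3n-2$. The part where $u\neq0$ is irreducible, and the rest has dimension $2n<3n-2$. So $C_2$ is irreducible. It contains the classes of all $(u,0,0)$ and $(0,v,0)$.
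\end{proof}

\subsection{Uhlenbeck spaces}\label{uhl}
Our references here are \cite{barth,drezet} and \cite[Chapter 8]{hl}. Let $\widetilde U_n$ be the moduli space of Gieseker semistable sheaves on $\PP^2$ of rank two, with $c_1=0$ and $c_2=n$. It is irreducible of dimension $4n-3$, locally factorial of Picard rank two, and has rational singularities.

The Barth morphism sends a sheaf to its curve of jumping lines, which has degree $n$ in the dual plane. If $\Theta$ is the pullback of the hyperplane class, then $K_{\widetilde U_n}=-6\Theta$. The Stein factorization of the Barth morphism is
$$\widetilde U_n\longrightarrow U_n\stackrel{\beta}{\longrightarrow}|\cO_{\check\PP^2}(n)|,$$
and the first map is a divisorial contraction. So $U_n$ is a Fano variety with rational Gorenstein singularities, $-K_{U_n}=6\Theta$, and its class group has rank one.

A point of $U_n$ is a pair $(E,z)$ of a slope polystable bundle and an effective zero-cycle. Writing $\Bun_k$ for the space of stable bundles with $c_2=k$, we have
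$$U_n=\bigsqcup_{k=0}^{n-2}\big(\Bun_{n-k}\times\Sym^k\PP^2\big)\ \sqcup\ \Sym^n\PP^2.$$
The pieces have codimensions $2k$ and $2n-3$, and on the last one $E=\cO^2$. The curve $\beta(E,z)$ is the sum of $\beta(E)$ and of the lines dual to the points of $z$.

\smallskip
Fix a double plane $\pi:S\to\PP^2$, branched over a smooth sextic $B$, with $\mathrm{Pic}(S)=\ZZ h$ and covering involution $\sigma$. Let $v=(1,0,1-n)$ be the Mukai vector of $S^{[n]}$. Let $M$ be the moduli space of semistable sheaves with vector $2v$, that is, of rank two with $c_1=0$ and $c_2=2n$. It is a locally factorial, terminal, primitive symplectic variety of dimension $8n-6$, and $H^2(M,\ZZ)\simeq v^\perp$; see \cite{kls} and \cite[\S1]{opr}. The determinant class $L$ corresponding to $(0,h,0)$ defines the Uhlenbeck contraction $M\to\bar M$. Its exceptional locus is the irreducible divisor $\partial$ of sheaves that are not locally free.

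Pullback by $\pi$ preserves slope semistability. If $E$ is slope semistable with $c_1=0$, then $H^0(E^{\vee\vee}(-3))=0$, so every saturated rank one subsheaf of degree zero of $\pi^*E$ is a pullback. Hence $\pi^*$ also preserves Gieseker semistability and slope stability. It pulls $L$ back to $2\Theta$, so it induces a finite morphism
$$j:U_n\to\bar M,\qquad (E,z)\mapsto(\pi^*E,\pi^*z).$$
From $\pi_*\cO_S=\cO\oplus\cO(-3)$ we see that $j$ embeds $\Bun_n$ in the smooth locus of $\bar M$. The image is fixed by the antisymplectic involution $\sigma$ and has half the dimension, so it is open in the fixed locus.

\subsection{The deepest stratum}
Let $p_1,\dots,p_n$ be distinct points of $\PP^2\setminus B$, and let $m=(\cO^2,\sum p_i)\in U_n$.

\begin{prop}\label{local}
There are isomorphisms of formal germs
$$(\bar M,j(m))\simeq(\AA^{4n}\times Q'_n,0),\qquad (U_n,m)\simeq(\AA^{2n}\times Q_n,0),$$
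such that the projection of $(U_n,m)$ to $Q_n\subset R_n$ is the composition of $j$ with $(\xi_1,\dots,\xi_n)$.
\end{prop}

\begin{proof}
We follow the method of \cite[\S2]{fmos2}. By \cite{tajakka}, the assignment $(E,\sum z_i)\mapsto E\oplus\bigoplus\cO_{z_i}[-1]$ maps $U_n$ and $\bar M$ finitely, and birationally onto their images, to good moduli spaces of Bridgeland semistable objects. The completed local ring of such a space at a polystable object is the ring of invariants of its hull \cite{ahr}. It suffices to prove the statement for these spaces. Indeed, they are then normal of dimensions $4n-3$ and $8n-6$ at the points considered, and Zariski's main theorem applies.

Put $G=\cO^2\oplus\bigoplus\cO_{p_i}[-1]$ and $\pi^{-1}(p_i)=\{q_i,q_{n+i}\}$. The space $\Ext^1(\pi^*G,\pi^*G)$ has coordinates
$$y_j\in T_{q_j}S,\qquad a_j\in\CC^2\otimes\wedge^2T_{q_j}S,\qquad b_j\in(\CC^2)^\vee\qquad(1\le j\le2n).$$
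By formality \cite{as}, the hull is equivariantly defined by the equations $b_ja_j=0$ and $\sum a_jb_j=0$. The automorphism group is $GL_2\times(\CC^*)^{2n}$. The torus invariants are generated by the $y_j$ and the nilpotent matrices $\xi_j=a_jb_j$. This gives the first isomorphism.

Pullback maps the hull of $G$ equivariantly to that of $\pi^*G$. Since $\pi$ is \'etale at the $q_i$, the functions $y_i,a_i,b_i$ with $i\le n$ restrict to coordinates on $\Ext^1(G,G)$, and they satisfy $b_ia_i=0$ on the hull. The invariant ring of the hull of $G$ is therefore a quotient of the completed local ring of $\AA^{2n}\times Q_n$. The latter is a domain of dimension $4n-3$, and the former has at least that dimension. So they coincide.
\end{proof}

By homogeneity the description of $U_n$ holds at any $n$ distinct points of $\PP^2$. The objects $G$ form a substack, defined in our charts by $a_i=b_i=0$. The order of vanishing along it gives a $PGL_3$-invariant filtration of $\cO_{U_n}$ along the configuration space. In the charts this is the filtration by degree in $\xi$. The leading term of $\xi_i$ lies intrinsically in $\fsl_2\otimes\wedge^2T_{p_i}\PP^2$. Hence, over the space of ordered configurations,
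\begin{equation}\label{gr}
\mathrm{gr}\,\cO_{U_n}=\bigoplus_{d\in\mathbb N^n}\CC[Q_n]_d\otimes K^d,\qquad K^d=K_{\PP^2}^{d_1}\boxtimes\dots\boxtimes K_{\PP^2}^{d_n}.
\end{equation}
As a first application we get the following facts, which also follow from the results of Danila and Abe on strange duality \cite{danila,abe}.

\begin{lemma}\label{sections}
The restriction $H^0(U_n,k\Theta)\to H^0(\Sym^n\PP^2,k\Theta)$ is injective for $k\le2$. For $k=1$ it is bijective, and $h^0(U_n,\Theta)=\binom{n+2}{2}$.
\end{lemma}

\begin{proof}
The leading term of a section has components in the line bundles $\boxtimes_i\cO(k-3d_i)$. These components extend across the diagonals of $(\PP^2)^n$, which have codimension two. For $k\le2$ this forces $d=0$. Surjectivity for $k=1$ follows from the description of $\beta$.
\end{proof}

\subsection{First order deformations}
In this subsection $n\ge4$. Let $\Sigma=\Bun_{n-1}\times\PP^2$ and $U^\circ=\Bun_n\sqcup\,\Sigma$. The complement of $U^\circ$ in $U_n$ has codimension four. We write $\cT$ for tangent sheaves. Our aim is to prove that $H^1(U^\circ,\cT)=0$.

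Fix a line $\ell$, and let $\CC^*$ act on $\AA^2=\PP^2\setminus\ell$ by homotheties, linear functions having weight one. Let $\Theta_\ell\in|\Theta|$ be the divisor where $\ell$ belongs to the jumping curve. Put $\Omega=U_n\setminus\Theta_\ell$ and $\Omega^\circ=\Omega\cap U^\circ$.

We recall the ADHM description of $\Omega$ \cite{nakajima,cb}. The group $G=GL_n\times SL_2$ acts on
$$W=\fgl_n^{\oplus2}\oplus\Hom(\CC^2,\CC^n)\oplus\Hom(\CC^n,\CC^2).$$
The zero fibre $Z_n$ of $\mu(A_1,A_2,I,J)=[A_1,A_2]+IJ$ is an integral complete intersection, and $\Omega=Z_n\git G$. The coordinates of $W$ have weight one. Over the stable bundles, $\mu$ is submersive and $G/\pm1$ acts freely. A closed orbit over $\Sigma$ is that of the direct sum of a stable bundle datum of size $n-1$ and a point of $\AA^2$. Its Luna slice is the product of a smooth factor with $\{(a,b)\in\CC^2\oplus(\CC^2)^\vee:ba=0\}$, on which $\CC^*$ acts. In particular $U_n$ has transverse singularity $N$, of type $A_1$, along $\Sigma$.

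\begin{lemma}\label{affine}
All weights of $H^1(\Omega^\circ,\cT)$ are positive.
\end{lemma}

\begin{proof}
Consider the complex of $\cO_\Omega$-modules
$$P^\bullet:\quad(\cO_{Z_n}\otimes\mathfrak g)^G\longrightarrow(\cO_{Z_n}\otimes W)^G\stackrel{d\mu}{\longrightarrow}(\cO_{Z_n}\otimes\fgl_n)^G,$$
placed in degrees $-1,0,1$. The first map is injective. On $\Omega^\circ$ the cohomology sheaf $\cH^0$ is $\cT$. This is clear over the stable bundles. Along $\Sigma$ it can be read on the slice: $\cT_N$ is generated by $\fsl_2$ and the Euler field, which all lift, and an invariant vector field inducing zero on $N$ is a multiple of the generator of the $\CC^*$-action.

We claim that the $P^i$ are maximal Cohen--Macaulay. We use the following criterion \cite[Theorem 4.4.3]{svdb}, valid since $W$ has stable points. If $\chi$ is dominant and $\chi+2\rho=\sum c_i\beta_i$, where the $\beta_i$ are the weights of $W$ and $-1<c_i\le0$, then the corresponding module of covariants on $W$ is Cohen--Macaulay.

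Let $e_i$ and $\pm\epsilon$ be the weights of $\CC^n$ and $\CC^2$. The last two summands of $W$ contribute the open set
$$\Pi=\Big\{\sum(c_ie_i+s_i\epsilon):\ |c_i|+|s_i|<2\Big\}.$$
So the criterion applies whenever $\chi+2\rho\in\Pi+\sum_{\alpha>0}[-2,2]\alpha$, the sum being over the positive roots of $GL_n$. Here $2\rho=\sum\alpha+2\epsilon$, and the weights of $\wedge^k\fgl_n$ lie in $\sum[-1,1]\alpha$. The weights of $\mathfrak g$ and $W$ are $0$, $e_i-e_j$, $\pm2\epsilon$ and $\pm e_i\pm\epsilon$, and adding $2\epsilon$ to any of them gives an element of $\Pi$.

Therefore the Koszul complex of $\mu$ resolves each $P^i$ by maximal Cohen--Macaulay modules on $W\git G$. It has length $n^2$, so $P^i$ has depth at least $\dim W\git G-n^2=\dim\Omega$. This proves the claim.

It follows that $H^1(\Omega^\circ,P^i)=H^2(\Omega^\circ,P^i)=0$, and the hypercohomology spectral sequences give
$$H^1(\Omega^\circ,\cT)=\ker\big(P^1/d\mu(P^0)\to H^0(\Omega^\circ,\cH^1)\big).$$
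A covariant $\phi\in P^1$ of degree $k$ has weight $k-2$. Suppose that $k\le2$ and that $\phi$ lies in this kernel. At a direct sum of data of sizes $n-1$ and $1$, the last diagonal entry of any matrix in the image of $d\mu$ is zero. So $\phi_{nn}$ vanishes at the general such sum, and at all of them since $Z_{n-1}$ is irreducible. In particular it vanishes when $I=J=0$ and $A_1,A_2$ are diagonal.

Now $\phi$ is a polynomial of degree at most two in $A_1,A_2$ and in traces of words, because $IJ=-[A_1,A_2]$. The power sums of $n-1$ points of $\AA^2$ satisfy no relation of degree at most two. Hence $\phi$ is a multiple of $[A_1,A_2]=d\mu(A_1,0,0,0)$, and its class is zero.
\end{proof}

\begin{lemma}\label{poles}
Every element of weight $\le0$ in $H^0(U^\circ,\cT(*\Theta_\ell)/\cT)$ is the polar part of a vector field on $\Omega^\circ$.
\end{lemma}

\begin{proof}
On $\Omega$, write the jumping curve as $1+af+bg+\cdots=0$, where $(a,b)$ stands for the line $1+ax+by=0$. The functions $f,g$ have weight one and simple poles along $\Theta_\ell$. On $\Sym^n\AA^2$ they equal $\sum x(p_i)$ and $\sum y(p_i)$. Their products with the two translation fields are four vector fields of weight zero, with independent polar parts. It is therefore enough to show that the sections of weight $\le0$ of $\cT(k\Theta_\ell)|_{\Theta_\ell\cap U^\circ}$ vanish for $k\ge2$, and span at most four dimensions for $k=1$.

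Let $\Gamma\subset\ell\times(\AA^2)^{n-1}$ be the set of $n$-tuples of distinct points. Each component of $\Theta_\ell$ is ample and $\mathbb Q$-Cartier, so it contains the irreducible divisor $\Theta_\ell\cap\Sym^n\PP^2$ of $\Sym^n\PP^2$, and hence the image of $\Gamma$. Near a point of this image, $U_n\simeq\AA^{2n}\times Q_n$ with $\Theta_\ell$ a coordinate hyperplane. So $\cT|_{\Theta_\ell}$ is reflexive there, and our sections extend to such points. Since $\cT|_{\Theta_\ell}$ has no embedded points, a nonzero section has a nonzero leading term along $\Gamma$. This term is invariant under permutations of $p_2,\dots,p_n$.

By \eqref{gr}, the graded pieces of $\cT(k\Theta_\ell)$ along $\Gamma$ are extensions of sums of the bundles
$$\text{(a)}\ \ \CC[Q_n]_d\otimes K^d\otimes T_{p_i}\PP^2(k\ell),\qquad\text{(b)}\ \ \mathrm{Der}(Q_n)_d\otimes K^d(k\ell),$$
where the twist by $\ell$ is on the first factor. Their sections extend to $\ell\times(\AA^2)^{n-1}$. So their weights are bounded below by the weights of the fibres over $\ell\times0$. At the origin, $K_{\PP^2}$ has weight $2$ and $T_{\PP^2}$ has weight $-1$. Along $\ell$ the weights are $-1$ for $K_{\PP^2}$, $1$ for $\cO(\ell)$, and $0,1$ for $T_{\PP^2}$. With $e=d_2+\dots+d_n$, the weight of $K^d(k\ell)$ is $k-d_1+2e$.

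To bound $d_1$, write $\xi_i=u_i^2$ with $u_i\in\CC^2$. This presents $Q_n$ as the quotient of the cone over $G(2,n)$ by sign changes, and the quotient map is \'etale in codimension one. The multidegree of a monomial in the Pl\"ucker coordinates has nonnegative entries, each at most the sum of the others. So $d\ge0$ and $d_1\le e$ in case (a). A nonzero derivation lifts to the cone over $G(2,n)$ and is nonzero on some Pl\"ucker coordinate. This gives $d\ge0$ and $d_1\le e+1$ in case (b).

In both cases all weights are at least $k+e-1$. Weight $\le0$ thus forces $k=1$ and $e=0$, and the section must be independent of $p_2,\dots,p_n$. In case (b) it also forces $d_1=1$, and the section lies in a sum of copies of $H^0(\ell,\cO(-2))=0$. In case (a) we have $d=0$ and $i\ge2$, and the section lies in $H^0(\ell,\cO(1))\otimes\CC^2$. By symmetry it does not depend on $i$, which leaves four dimensions.
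\end{proof}

\begin{prop}\label{T1}
For $n\ge4$, the space of first order deformations of $U_n$ embeds in $H^0(\PP^2,\cO(6))$.
\end{prop}

\begin{proof}
By the two lemmas and the exact sequence
$$H^0(\Omega^\circ,\cT)\to H^0(U^\circ,\cT(*\Theta_\ell)/\cT)\to H^1(U^\circ,\cT)\to H^1(\Omega^\circ,\cT),$$
all weights of $H^1(U^\circ,\cT)$ are positive. This space is a rational representation of $PGL_3$, so it is zero. Since $U_n$ is normal, a first order deformation is determined by its restriction to $U^\circ$. Hence first order deformations embed in $H^0(\Sigma,\mathcal L)$, where $\mathcal L=\mathcal Ext^1(\Omega^1_{U^\circ},\cO)$.

The sheaf $\mathcal L$ is a line bundle on $\Sigma$. The normal cone of $\Sigma$ is defined in a rank three bundle $\mathcal N$ by a nondegenerate $\mathcal L$-valued quadratic form. So $(\det\mathcal N)^2=\mathcal L^3$, while adjunction gives $\omega_\Sigma\otimes\omega_{U_n}^{-1}=\det\mathcal N\otimes\mathcal L^{-1}$. On $\Sigma=\Bun_{n-1}\times\PP^2$ we have
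$$\omega_\Sigma=\cO(-6\Theta)\boxtimes\cO(-3),\qquad\omega_{U_n}|_\Sigma=\cO(-6\Theta)\boxtimes\cO(-6).$$
Therefore $\mathcal L=(\omega_\Sigma\otimes\omega_{U_n}^{-1})^2=\cO\boxtimes\cO(6)$. Finally $H^0(\Bun_{n-1},\cO)=\CC$, since $\Bun_{n-1}$ has a complement of codimension two in $U_{n-1}$.
\end{proof}

\section{The Coble variety}

We return to the case of any $n\ge3$. We first deform $\bar M$ together with its involution, then follow the fixed component $j(U_n)$, and finally determine its singularities.

\subsection{Deforming the involution}\label{family}
The singular locus of $M$ consists of the sums $I_Z\oplus I_{Z'}$ \cite{kls}. By formality \cite{as}, $M$ is locally a product along each of the two strata $Z\ne Z'$ and $Z=Z'$. Along the second one the local model is $V\times C$, with $V=T_ZS^{[n]}$. These models show that $\Sing M$ is normal, so $\Sing M\simeq\Sym^2S^{[n]}$. Restriction to the diagonal identifies the rational second cohomology groups of $M$ and $S^{[n]}$, and is twice an isometry \cite[\S1]{opr}. It sends $L$ to $2H$, where the class $H$ induced by $h$ has square two and divisibility one.

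The space $\Def^{lt}(M)$ of locally trivial deformations is smooth and satisfies local Torelli \cite{bl}. Let $D$ be the smooth hypersurface where $L$ remains algebraic, and $\cM\to D$ the corresponding family. The double cover of $\Sing M$ branched along the diagonal extends over $D$. It gives a deformation of $S^{[n]}\times S^{[n]}$ compatible with the exchange of factors. Such a deformation has the form $\cX\times_D\cX$. Thus
$$\Sing M_t=\Sym^2X_t,$$
and by local Torelli $\cX\to D$ is the Kuranishi family of the pair $(S^{[n]},H)$.

The contraction $M\to\bar M$ deforms, which gives a map $p:\Def^{lt}(M)\to\Def(\bar M)$ and a morphism $\cM\to\bar\cM$ of flat families over $D$.

\begin{lemma}\label{tau}
The involution $\sigma$ of $\bar M$ extends to a fibrewise antisymplectic involution $\tau$ of $\bar\cM\to D$.
\end{lemma}

\begin{proof}
By \cite[\S3]{lmp}, $p$ is a Galois cover of its image, with group generated by the reflection $r$ in the class of $\partial$. The involution $\sigma$ acts on both Kuranishi families, compatibly with $p$. It fixes $L$ and $\partial$, and acts by $-1$ on their orthogonal in $H^2(M)$. So $\sigma=-r$ on $L^\perp$, and by local Torelli $\sigma$ and $r$ agree on $D$. Hence $\sigma\circ p=p\circ r=p$ on $D$, and $\sigma$ acts on the fibres of $\bar\cM$. Its action on $H^2(\cO)$ is constant, equal to $-1$.
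\end{proof}

\noindent{\it Hypothesis.} We restrict all families to a very general disc $\Delta\subset D$ through the origin, which we shrink when needed. From now on $t$ is a very general point of $\Delta$.

\medskip
Then $M_t$ and $X_t$ have Picard rank one, $M_t=\bar M_t$, and $(X_t,H)$ is a very general point of $\cK_n$. On $\Sym^2X_t$ the involution $\tau$ lifts to $X_t\times X_t$. Automorphisms of this product permute the factors \cite{beauville}, so $\tau$ is induced by an involution of $X_t$. That involution is antisymplectic and fixes $H$, so it is $\iota$.

Let $F_t\subset X_t$ be the fixed locus of $\iota$, a connected manifold of dimension $n$ \cite{fmos1}. The fixed locus of $\tau$ in $\Sing M_t$ is the union of two irreducible varieties of dimension $2n$,
\begin{equation}\label{two}
Y_t=\{x+\iota x\}\simeq X_t/\iota\qquad\text{and}\qquad\Sym^2F_t,
\end{equation}
which meet along the diagonal copy of $F_t$.

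\subsection{Deforming the Uhlenbeck space}
Near $j(\Bun_n)$ the family $\bar\cM$ is smooth, so the fixed locus of $\tau$ is smooth over $\Delta$. Let $\cU$ be the normalization of the component of the fixed locus that contains $j(\Bun_n)$. After shrinking $\Delta$ and passing to a connected component, we may assume that $\cU\to\Delta$ has connected fibres. Since $U_n$ is normal, $j$ lifts to a finite morphism $\nu:U_n\to\cU_0$.

\begin{prop}\label{flat}
The morphism $\nu$ is an isomorphism onto the scheme-theoretic fibre $\cU_0$.
\end{prop}

\begin{proof}
It identifies $\Bun_n$ with a smooth open subscheme of $\cU_0$, and $U_n\setminus\Bun_n$ has codimension two. By Grothendieck's connectedness theorem, a Cartier divisor in a normal space is locally connected in codimension one. So $\cU_0$ has no component other than $\nu(U_n)$. It has no embedded points, hence it is reduced.

We conclude by adapting an argument of Elkik \cite{elkik}. The residue along $\Bun_n$ defines a map $\omega_\cU(\cU_0)\to\nu_*\omega_{U_n}$. Take a resolution $f:\cU'\to\cU$ on which the strict transform $U'$ of $\cU_0$ is smooth. Grauert--Riemenschneider vanishing makes
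$$f_*\omega_{\cU'}(U')\longrightarrow f_*\omega_{U'}=\nu_*\omega_{U_n}$$
surjective, the equality holding because $U_n$ has rational singularities. So the residue map is surjective.

Given $x\in\cU_0$, choose a local section $s$ of $\omega_\cU(\cU_0)$ whose residue generates the line bundle $\omega_{U_n}$ along $\nu^{-1}(x)$. Near $x$, the zero divisor of $s$ misses $\Bun_n$. It therefore meets the Cartier divisor $\cU_0$ in codimension at least two in $\cU_0$, which forces it to be empty. Thus $s$ generates $\omega_\cU(\cU_0)$, and $\cO_\cU\to\nu_*\cO_{U_n}$ is surjective.
\end{proof}

Consequently the fibres of $\cU$ are irreducible, with rational Gorenstein singularities \cite{elkik}. By Kawamata--Viehweg vanishing, restriction gives $\mathrm{Pic}(\cU)\simeq\mathrm{Pic}(U_n)$, and the sections of $k\Theta$ extend for $k\geq 0$. On $\cU_t$ the class $\Theta$ is ample and base point free, with $-K=6\Theta$ and $L=2\Theta$. Moreover $\cU_t$ is the normalization of an irreducible component $U'_t$ of the fixed locus of $\tau$ in $M_t$.

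\subsection{The singular locus}

\begin{lemma}\label{singular}
Some component of $\Sing\cU$ dominates $\Delta$ and contains $\Sym^n\PP^2$. In particular $U'_t$ meets $\Sing M_t$.
\end{lemma}

\begin{proof}
We work in the completed local rings at a point $m$ as in Proposition \ref{local}. By Lemma \ref{extend}, the morphism $(\xi_1,\dots,\xi_n)$ to $R_n$ extends from $\bar M$ to $\bar\cM$. Pull it back to $\cU$, and lift the $2n$ coordinates of the smooth factor of $U_n$. We obtain a closed embedding of the formal germ $(\cU,m)$ in $\AA^{2n}\times R_n\times\Delta$, with special fibre $\AA^{2n}\times Q_n$. By flatness, its ideal is generated by a regular sequence of length $n$.

If the quotient of a local ring by a regular sequence is regular, so is the ring. Hence $\cU$ is singular along its intersection with $\AA^{2n}\times\Sing R_n\times\Delta$. This intersection has dimension at least $(3n+1)-n=2n+1$, while its special fibre is $\AA^{2n}\times0$. This proves the first claim. So $\cU_t$ is singular. The second claim follows, because the fixed locus of $\tau$ is smooth away from $\Sing M_t$.
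\end{proof}

\begin{lemma}\label{avoid}
The variety $U'_t$ does not contain $\Sym^2F_t$. The limit of $F_t$ in $\bar M$ contains $j(\Sym^nB)$.
\end{lemma}

\begin{proof}
The image of $\cX$ in $\bar\cM$ is $\tau$-invariant. Near a reduced subscheme in $X_0=S^{[n]}$, Zariski's main theorem identifies $\cX$ with the normalization of this image. So $\iota$ extends there, and acts as $\sigma$ on $X_0$. Its fixed locus is smooth over $\Delta$. Thus every reduced subscheme $Z$ of length $n$ of the ramification curve lies on a local section of fixed points. The image of $Z$ in $\bar M$ is $(\cO^2,2Z)=j(\cO^2,\pi(Z))$, which gives the second claim.

Take two disjoint such subschemes $Z,Z'$. The sum of the two sections lies in $\Sym^2F_t$ and has limit $(\cO^2,Z+Z')$. This point is not in $j(U_n)$, since a cycle $\pi^*z$ has even multiplicities along the ramification curve. So the sum is not contained in the image of $\cU$.
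\end{proof}

\begin{theorem}\label{coble}
The variety $\cU_t$ is a Coble variety, with singular locus $Y_t$ and canonical cover $(X_t,H)$. The restriction $H^0(\cU_t,\Theta)\to H^0(X_t,H)$ is an isomorphism.
\end{theorem}

\begin{proof}
Near a fixed point, the decomposition of $M_t$ as the product of its stratum and a transverse cone can be made $\tau$-equivariant. To see this, choose eigencoordinates on the stratum. Extend them, and the coordinate vector fields, to eigenfunctions and eigenvector fields on $M_t$ by averaging. The functions cut out an invariant transverse slice, and the flows of the vector fields give the decomposition.

It follows that $U'_t$ meets the fixed locus of each stratum in an open and closed subset. By \eqref{two}, the connected components of these loci in $\Sing M_t$ are $Y_t\setminus F_t$, $\Sym^2F_t\setminus F_t$ and $F_t$. By Lemma \ref{avoid}, $U'_t$ misses the second one. By Lemma \ref{singular}, it contains one of the other two. Being closed, it contains $F_t$ in either case.

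At a point $x\in F_t$, write the formal germ of $M_t$ equivariantly as $T_xX_t\times C$. By Lemma \ref{cone} we may assume that $\tau$ acts on $C$ through a linear involution $g$ of $V$. The fixed locus in $\Sing M_t$ has the branches $T_xF_t\times(V^\pm/\pm1)$, which must be those of \eqref{two}. So $\dim V^\pm=n$.

The variety $U'_t$ provides a component of the fixed locus of $g$ in $C$ that has dimension $3n-3$ and meets the smooth locus. If $g$ were symplectic, then $n=\dim V^+$ and $3n-3$ would both be even, which is absurd. So $g^*\omega=-\omega$, and the germ of the fixed locus of $\tau$ is $T_xF_t\times(C_1\cup C_2)$.

The germ of $U'_t$ is a union of components of this germ. It cannot contain $T_xF_t\times C_2$, which contains the germ of $\Sym^2F_t$. Hence
$$(U'_t,x)=T_xF_t\times C_1\simeq(\AA^n\times R_n,0).$$
The singular locus of this germ is one of the two branches above, necessarily $Y_t$. So $U'_t$ contains $Y_t$. Its germ is the same at all points of the connected set $Y_t\setminus F_t$, and it is smooth outside $Y_t$. By Artin approximation, $U'_t$ is \'etale locally isomorphic to $\AA^n\times R_n$. In particular it is normal, so $U'_t=\cU_t$ is a Coble variety.

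Since $X_t\setminus F_t$ is simply connected, it is the only nontrivial double cover of $Y_t\setminus F_t$. Thus $X_t$ is the canonical cover. The map $x\mapsto x+\iota x$ pulls $L=2\Theta$ back to $2H$, hence $\Theta$ to $H$.

Finally, both spaces of sections have dimension $\binom{n+2}{2}$, by Lemma \ref{sections} and Riemann--Roch. The limit of $Y_t$ contains $\Sym^n\PP^2$ by Lemma \ref{singular}. A nonzero section of $\Theta$ vanishing on $Y_t$ would specialize to a nonzero section vanishing on $\Sym^n\PP^2$, contradicting Lemma \ref{sections}.
\end{proof}

\subsection{A locally complete family}\label{spread}
Embed the fibres of $\cU$ in a projective space $\PP^r$ by a complete linear system $|k\Theta|$, and let $\mathcal G=PGL_{r+1}$. Let $\mathcal Z$ be the smallest closed subvariety of the Hilbert scheme that is defined over $\overline{\mathbb Q}$ and contains the image of $\mathcal G\times\Delta$. It is irreducible and $\mathcal G$-invariant, and it contains $[U_n]$.

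A very general point of $\mathcal G\times\Delta$ maps to a point of $\mathcal Z$ that is generic over $\overline{\mathbb Q}$. The conclusions of Theorem \ref{coble} involve finitely many algebraic data, so they spread out to a dense open subset $\mathcal Z^\circ$. Over it the canonical covers form a smooth polarized family containing $(X_t,H)$. Since this pair is very general in $\cK_n$, we obtain:

\begin{coro}\label{dominant}
For every $n\ge3$, the points of $\mathcal Z^\circ$ are Coble varieties, and their canonical covers define a dominant morphism $\mathcal Z^\circ\to\cK_n$.
\end{coro}

\begin{theorem}\label{main}
For $n\ge4$, the space $\Def(U_n)$ is smooth, with tangent space $H^0(\PP^2,\cO(6))$. Its general fibre is a Coble variety from $\mathcal Z^\circ$, and the canonical covers of these fibres form a locally complete family.
\end{theorem}

\begin{proof}
Let $[U]\in\mathcal Z^\circ$. A connected group of automorphisms of $U$ acts trivially on $Y$, since $X$ has no vector fields. It then acts trivially on $|\Theta|=|H|$, and so on $U$, because $|\Theta|$ defines a finite morphism. Hence stabilizers in $\mathcal G$ are finite, and Corollary \ref{dominant} gives
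$$\dim\mathcal Z\ge\dim\mathcal G+20.$$

Let $T^1$ be the space of first order deformations of $U_n$. By the Euler sequence and Kawamata--Viehweg vanishing, $H^0(\cT_{\PP^r}|_{U_n})$ is the Lie algebra of $\mathcal G$ and $H^1(\cT_{\PP^r}|_{U_n})=0$. So the Hilbert scheme is smooth over $\Def(U_n)$ at $[U_n]$, and its tangent space there has dimension
$$\dim\mathcal G-h^0(\cT_{U_n})+\dim T^1\le\dim\mathcal G-8+28.$$
Here we used the action of $PGL_3$ and Proposition \ref{T1}. Both inequalities must be equalities. Thus $\dim T^1=28$, and near $[U_n]$ the Hilbert scheme is smooth and equal to $\mathcal Z$.
\end{proof}

Together with Corollary \ref{dominant}, this proves Theorem \ref{A}.

\section{The sextic in $\PP(1^{10},2)$}

\subsection{Equations of the sixfold}
We now take $n=3$. The Barth morphism $U_3\to\PP^9$ has degree three: a general bundle corresponds to a plane cubic with one of its three ineffective theta characteristics \cite{barth}.

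\begin{theorem}\label{sextic}
Let $(X,H)\in\cK_3$ be general. There is a Coble variety $U$ with canonical cover $X$ that is a sextic $\Phi=w^3+f_4w+f_6=0$ in $\PP(1^{10},2)$. Moreover:
\begin{enumerate}
\item forms of degree $k$ restrict isomorphically to $H^0(X,kH)$ for $k=1,2$;
\item $Y=X/\iota$ is defined as a scheme by the equations
$$3w^2+f_4=0,\qquad w\,\partial_if_4+\partial_if_6=0\quad(0\le i\le9);$$
\item $U$ is the only sextic singular along $Y$;
\item every small locally trivial deformation of $U$ in $\PP(1^{10},2)$ is the sextic attached to a member of $\cK_3$.
\end{enumerate}
\end{theorem}

\begin{proof}
By section \ref{spread}, it is enough to prove the first assertion and (1)--(3) for $U=\cU_t$. We drop the index $t$.

The system $|\Theta|$ defines a finite flat morphism $\beta:U\to\PP^9$ of degree three. Kawamata--Viehweg vanishing and Serre duality give $H^i(U,k\Theta)=0$ for $0<i<9$ and all $k$. By Horrocks' criterion, $\beta_*\cO_U=\cO\oplus\cO(-a)\oplus\cO(-b)$ with $0<a\le b$. The relative dualizing sheaf is $\cO(4\Theta)$, so $\{0,a,b\}=\{4,4-a,4-b\}$ and $(a,b)=(2,4)$.

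The section ring of $\Theta$ is thus free over $\CC[x_0,\dots,x_9]$, on generators $1,w,z$ of degrees $0,2,4$. The element $w$ generates a cubic field extension, so $1,w,w^2$ are independent. Hence the constant coefficient of $z$ in $w^2$ is nonzero, and we can take $z=w^2$. Completing the cube gives the equation $\Phi$.

The variety $R_3$ is the hypersurface $u^2=\det(g_{ij})$, where $(g_{ij})$ is a symmetric $3\times3$ matrix. Its Jacobian ideal is generated by $u$ and the $2\times2$ minors, so it is radical. This proves (2). It also shows that along $F$ the Hessian of $\Phi$ has rank one, with kernel the Zariski tangent space of $Y$.

We claim that the following spaces are zero:
\begin{itemize}
\item[(i)] forms of degree two in $(x,w)$ vanishing on $F$;
\item[(ii)] cubic forms in $x$ vanishing on $F$;
\item[(iii)] sextic forms in $x$ singular along $\beta(Y)$.
\end{itemize}
By semicontinuity and Lemmas \ref{singular} and \ref{avoid}, we may replace $F$ and $Y$ by $\Sym^3B$ and $\Sym^3\PP^2$ inside $U_3$. A form of degree less than six that vanishes on $\Sym^3B$ vanishes on $\Sym^3\PP^2$, since $B$ is a sextic. So (i) follows from Lemma \ref{sections}.

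The variety $\beta(\Sym^3\PP^2)$ parametrizes triangles. Every smooth plane cubic lies on a Hesse pencil, which contains four triangles. A cubic form vanishing at four points of a line, or a sextic form singular at four of its points, vanishes on that line. This proves (ii) and (iii).

Riemann--Roch gives $h^0(X,2H)=56$, so (1) follows from (i) and Theorem \ref{coble}.

Let $\Phi'$ be a sextic singular along $Y$. At each point of $F$ its Hessian kills the tangent space of $Y$, so it is a multiple of the Hessian of $\Phi$. The ratio is a regular function on the connected projective manifold $F$, hence a constant. After subtracting a multiple of $\Phi$, we may assume that all second derivatives of $\Phi'$ vanish on $F$. By (i), $\partial_w^2\Phi'=0$, so $\Phi'=f'_4w+f'_6$. By (ii) the derivatives of $f'_4$ vanish, and then $f'_6=0$ by (iii). This proves (3).

A small locally trivial deformation of $U$ is a Coble variety. Its canonical cover $(X',H')$ is a small deformation of $(X,H)$, so it has a sextic of its own. Both sextics satisfy (1), so the two embeddings of $X'/\iota$ differ by an automorphism of $\PP(1^{10},2)$. By (3) the sextics agree, which proves (4).
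\end{proof}

In other words, $\cK_3$ is birational to an irreducible component of the space of Coble sextics in $\PP(1^{10},2)$, taken up to change of coordinates.

\subsection{The image in $\PP^9$}

\begin{coro}\label{image}
For $(X,H)\in\cK_3$ general, the morphism $X/\iota\to\PP^9$ defined by $|H|$ is injective but is not an immersion. Its image is a non-normal sixfold of degree $60$.
\end{coro}

\begin{proof}
A point of $Y$ over $x\in\PP^9$ is a multiple root of $w^3+f_4(x)w+f_6(x)$, and a cubic polynomial has at most one. So the morphism is injective, and its image has degree $H^6/2=60$.

The section $w$ of an ample line bundle vanishes somewhere on the threefold $F$. At such a point the Hessian of $\Phi$ is a symmetric matrix of rank one whose diagonal entry $\partial_w^2\Phi=6w$ is zero. The corresponding row vanishes, so $\partial_w$ is tangent to $Y$. This vector is killed by the projection to $\PP^9$. The finite birational morphism from $Y$ to its image is therefore not an isomorphism.
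\end{proof}

We can now settle the question left open in the last section of \cite{bm}.

\begin{coro}\label{genusten}
If $S$ is a very general K3 surface of genus ten, the image of $S^{[3]}$ by $|\cH_3-2\delta|$ is not normal.
\end{coro}

\begin{proof}
The class $\cH_3-2\delta$ is nef of square two. By \cite{bm}, it defines a morphism of degree two onto its image $Y_0\subset\PP^9$, so $Y_0$ has degree $60$. Deform the pair over a disc to a general member of $\cK_3$. The sections extend, and the image of the total space is a flat family of subschemes of $\PP^9$. Its general fibre has degree $60$. The special fibre is supported on $Y_0$, so it is generically reduced.

If $Y_0$ were normal, Hironaka's lemma \cite[III.9.12]{hartshorne} would show that the special fibre is $Y_0$ as a scheme. Nearby fibres would then be normal, contradicting Corollary \ref{image}.
\end{proof}

\subsection{Closing remarks}

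\subsubsection*{Aronhold and L\"uroth}
The argument of Theorem \ref{sextic} also presents $U_3$ as a sextic. There $f_4$ and $f_6$ are $SL_3$-invariant, so they are multiples of the two Aronhold invariants of ternary cubics. The general hyperk\"ahler sixfold of degree two is thus encoded by a simultaneous deformation of these invariants.

For $n\ge4$ the Barth morphism is birational onto its image \cite{lpt}, and this property is open. So $|\Theta|$ maps the general Coble variety of Theorem \ref{A} birationally onto its image. For $n=4$ this image is a hypersurface of degree $54$ in $\PP^{14}$, deforming the hypersurface of L\"uroth quartics.

\subsubsection*{Parametrizations}
For large $n$ the space $\cK_n$ is of general type (see \cite{bbbf}), so the deformations in Theorem \ref{A} cannot be parametrized rationally. For $n=3$ it would be interesting to express $f_4$ and $f_6$ in terms of linear algebra data, in the way an EPW sextic is obtained from a Lagrangian subspace.

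\begin{thebibliography}{99}
\bibitem{abe} T. Abe, {\it Deformation of rank 2 quasi-bundles and some strange dualities for rational surfaces}, Duke Math. J. 155 (2010).
\bibitem{ahr} J. Alper, J. Hall, D. Rydh, {\it A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).
\bibitem{as} E. Arbarello, G. Sacc\`a, {\it Singularities of Bridgeland moduli spaces for K3 categories: an update}, arXiv, 2023.
\bibitem{bl} B. Bakker, C. Lehn, {\it The global moduli theory of symplectic varieties}, J. Reine Angew. Math. 790 (2022).
\bibitem{bbbf} I. Barros, P. Beri, E. Brakkee, L. Flapan, {\it Kodaira dimension of moduli spaces of hyperk\"ahler varieties}, arXiv, 2022.
\bibitem{barth} W. Barth, {\it Moduli of vector bundles on the projective plane}, Invent. Math. 42 (1977).
\bibitem{blmnps} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry, P. Stellari, {\it Stability conditions in families}, Publ. Math. IH\'ES 133 (2021).
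\bibitem{beauville} A. Beauville, {\it Some remarks on K\"ahler manifolds with $c_1=0$}, Progr. Math. 39, Birkh\"auser, 1983.
\bibitem{bm} P. Beri, L. Manivel, {\it A birational involution}, arXiv, 2022.
\bibitem{cb} W. Crawley-Boevey, {\it Geometry of the moment map for representations of quivers}, Compositio Math. 126 (2001); {\it Normality of Marsden--Weinstein reductions for representations of quivers}, Math. Ann. 325 (2003).
\bibitem{danila} G. Danila, {\it Sections du fibr\'e d\'eterminant sur l'espace de modules des faisceaux semi-stables de rang 2 sur le plan projectif}, Ann. Inst. Fourier 50 (2000).
\bibitem{debarre} O. Debarre, {\it Hyperk\"ahler manifolds}, arXiv:1810.02087.
\bibitem{drezet} J.-M. Dr\'ezet, {\it Groupe de Picard des vari\'et\'es de modules de faisceaux semi-stables sur $\PP_2(\CC)$}, Ann. Inst. Fourier 38 (1988).
\bibitem{elkik} R. Elkik, {\it Singularit\'es rationnelles et d\'eformations}, Invent. Math. 47 (1978).
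\bibitem{fmos1} L. Flapan, E. Macr\`i, K. O'Grady, G. Sacc\`a, {\it The geometry of antisymplectic involutions, I}, Math. Z. 300 (2022).
\bibitem{fmos2} L. Flapan, E. Macr\`i, K. O'Grady, G. Sacc\`a, {\it The geometry of antisymplectic involutions, II}, arXiv:2309.02238.
\bibitem{hartshorne} R. Hartshorne, {\it Algebraic geometry}, Springer, 1977.
\bibitem{hl} D. Huybrechts, M. Lehn, {\it The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge, 2010.
\bibitem{kls} D. Kaledin, M. Lehn, C. Sorger, {\it Singular symplectic moduli spaces}, Invent. Math. 164 (2006).
\bibitem{lmp} C. Lehn, G. Mongardi, G. Pacienza, {\it The Morrison--Kawamata cone conjecture for singular symplectic varieties}, arXiv:2207.14754.
\bibitem{lpt} J. Le Potier, A. Tikhomirov, {\it Sur le morphisme de Barth}, Ann. Sci. \'Ec. Norm. Sup. 34 (2001).
\bibitem{nakajima} H. Nakajima, {\it Lectures on Hilbert schemes of points on surfaces}, AMS, 1999.
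\bibitem{nr} M. S. Narasimhan, S. Ramanan, {\it $2\theta$-linear systems on abelian varieties}, in Vector bundles on algebraic varieties, Oxford, 1987.
\bibitem{ogrady} K. O'Grady, {\it Irreducible symplectic 4-folds and Eisenbud--Popescu--Walter sextics}, Duke Math. J. 134 (2006).
\bibitem{ogrady26} K. O'Grady, {\it HK manifolds of type $K3^{[a^2+1]}$ as moduli spaces of projective bundles on HK manifolds of type $K3^{[2]}$}, arXiv:2606.03775.
\bibitem{opr} C. Onorati, A. Perego, A. Rapagnetta, {\it Locally trivial monodromy of moduli spaces of sheaves on K3 surfaces}, arXiv:2309.10397.
\bibitem{ppz} A. Perry, L. Pertusi, X. Zhao, {\it Stability conditions and moduli spaces for Kuznetsov components of Gushel--Mukai varieties}, Geom. Topol. 26 (2022).
\bibitem{prrs} B. Piroddi, \'A. D. R\'ios Ortiz, A. Rojas, J. Song, {\it Coble type hypersurfaces and hyperk\"ahler fourfolds}, arXiv:2606.10884.
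\bibitem{svdb} \v S. \v Spenko, M. Van den Bergh, {\it Non-commutative resolutions of quotient singularities for reductive groups}, Invent. Math. 210 (2017); arXiv:1502.05240.
\bibitem{tajakka} T. Tajakka, {\it Uhlenbeck compactification as a Bridgeland moduli space}, arXiv:2007.12237.
\bibitem{vdb} M. Van den Bergh, {\it Trace rings of generic matrices are Cohen--Macaulay}, J. Amer. Math. Soc. 2 (1989).
\end{thebibliography}

\end{document}
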